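\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\bk}{\Bbbk}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A Stone--Weierstrass theorem for vector fields]{A Stone--Weierstrass theorem for Lie algebras of vector fields}
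\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lie algebra of vector fields on a smooth affine variety contains every vector field if and only if it realizes all $3$-jets at one point and preserves no proper non-constant subalgebra of the ring of functions. There are parallel criteria for divergence-free and Hamiltonian vector fields. It follows that the Lie algebra of vector fields on any smooth affine variety has two generators. It also follows that smooth flexible affine surfaces, and smooth flexible affine varieties with a nontrivial action of $\mathrm{SL}_2$, have the algebraic density property.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth irreducible affine variety, with ring of functions $A$ and Lie algebra of vector fields $\cV$. Most of what is known about the representations of $\cV$ depends on the possibility of multiplying a vector field by a function. This is built into the notion of an $A\cV$-module \cite{BFN19}. It is also the starting point of Bouaziz and Rocha \cite{BR23}, who use the elements $\Omega_p(f,\eta)=(f\otimes1-1\otimes f)^p(1\otimes\eta)$ to prove that $\cV$ acts on a finite $A\cV$-module through a differential operator. A Lie subalgebra $\fh\subset\cV$ given by generators comes with no such multiplication, and it is usually hard even to decide whether $\fh=\cV$.

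This question arises in two places. Billig and Bouaziz \cite{BB24} conjectured that $\cV$ is finitely generated. Generators for the affine space are given in \cite{And19,Bel}, and recent work on $\cV$ and its subalgebras includes \cite{AR26,Bou26,BI26}. In complex geometry, $X$ has the \emph{algebraic density property} if $\cV$ is generated by complete vector fields \cite{Var01}. This is the hypothesis under which the approximation theory of Anders\'en and Lempert \cite{AL92} extends to $X$. It has been verified for many classes of varieties, mostly by finding compatible pairs of vector fields \cite{KK08,DDK10,KK17,ADFHK}, and for certain Gizatullin surfaces \cite{And18}.

Our purpose is to answer the question in general, see Theorem \ref{thm:main}. We prove that \emph{$\fh=\cV$ if and only if $\fh$ realizes all $3$-jets at a single point and preserves no subalgebra of $A$ other than the constants and $A$}. In dimension at least two, $2$-jets suffice. Geometrically, the second condition says that $\fh$ moves any two points independently and has unbounded poles at infinity. The same criterion decides whether a Lie algebra of divergence-free or Hamiltonian vector fields contains the derived algebra of all such fields. As a consequence, $\cV$ is generated by a general pair of vector fields (Theorem \ref{thm:two}). We also obtain the algebraic density property for all smooth flexible surfaces and all smooth flexible varieties on which $\mathrm{SL}_2$ acts nontrivially (Corollary \ref{cor:adp}). For arbitrary flexible varieties we reduce it to the condition at infinity, which we leave open.

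The idea is to recover the missing functions from the action of $U(\fh)$ on a suitable finite $A\cV$-module. In the absence of an invariant form, we use the adjoint module and a polynomial discovered by Razmyslov \cite{Raz88,Raz94}. That polynomial, and the alternation technique behind it, are his. In the presence of a volume or symplectic form no such operator exists on the adjoint module. We then construct substitutes for the elements $\Omega_p$ inside $\fh\otimes\fh$ by counting dimensions, and let them act on other modules.

The paper is arranged as follows. Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:adjoint} we treat the adjoint module and describe the subalgebras of $\cV$ that realize all jets at a point. Section \ref{sec:diagonal} deals with divergence-free and Hamiltonian fields. The criterion is proved in Section \ref{sec:stable}. Section \ref{sec:appl} contains the applications and a version for compact manifolds.

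\section{Preliminaries}\label{sec:prelim}

The ground field $\bk$ is algebraically closed of characteristic $0$, and $n=\dim X\geq1$. We write $\Omega^1$ for the module of $1$-forms, $K$ for the fraction field of $A$, and $F$ for an algebraic closure of $K$. Put $T=F\otimes_A\cV$. Subalgebras of $A$ contain $1$. An ideal or subalgebra of $A$ is \emph{$\fh$-stable} if every element of $\fh$ maps it into itself.

We work with a Lie algebra $\cG$ and a subspace $\cG'\supset[\cG,\cG]$ of one of three types.
\begin{enumerate}
\item[(W)] $\cG=\cG'=\cV$.
\item[(S)] Here $n\geq3$, $\omega$ is a nowhere vanishing $n$-form, and $\cG=\{\eta\mid L_\eta\omega=0\}$. Define $\delta:\Lambda_A^2\cV\to\cG$ by $i_{\delta(\eta\wedge\mu)}\omega=d\,i_\eta i_\mu\omega$, and let $\cG'=\delta(\Lambda_A^2\cV)$. For $\eta,\mu\in\cG$ we have $[\eta,\mu]=\delta(\eta\wedge\mu)$.
\item[(H)] Here $\omega$ is a symplectic form and $\cG=\{\xi_f\mid f\in A\}$ consists of the Hamiltonian fields. Let $\delta:\cV\to A$ be the divergence, and let $\cG'=\{\xi_{\delta\eta}\mid\eta\in\cV\}$. For $\eta\in\cG$ we have $[\eta,\xi_f]=\xi_{\eta(f)}$ and $\eta(f)=\delta(f\eta)$.
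\end{enumerate}
In cases (S) and (H), $\cG/\cG'$ is a quotient of a de Rham cohomology group of $X$, so it is finite dimensional.

At a point $x\in X$ choose formal coordinates $u_1,\dots,u_n$ in which $\omega$, if present, is constant. The formal vector fields preserving $\omega$ (all of them in case (W)) form a Lie algebra $\fg=\prod_{j\geq-1}\fg_j$. The coefficients of an element of $\fg_j$ have degree $j+1$, and $\fg_0$ is $\mathfrak{gl}_n$, $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$. We use the following standard facts \cite{Fuk86}. For $j\geq1$ the $\fg_0$-module $\fg_j$ is irreducible, except in case (W) with $n\geq2$, where it is the sum of the divergence-free fields and one other irreducible module. Moreover, $[\fg_1,\fg_j]=\fg_{j+1}$ for $j\geq1$ if $n\geq2$, and for $j\geq2$ if $n=1$.

\begin{definition}
A subalgebra $\fh\subset\cG$ is \emph{dense at $x$} if its image in $\fg$ is dense. By the facts above, it is enough that $\fh$ realizes all $2$-jets of elements of $\fg$, or all $3$-jets if $n=1$.
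\end{definition}

A \emph{tensor module} is the finite $A\cV$-module $M$ associated with a rational representation $\rho$ of $\mathrm{GL}_n$. In local coordinates the action is
\begin{equation}\label{eq:tensor}
\eta\cdot m=\sum_j\eta^j\partial_jm+\rho(D\eta)m,
\end{equation}
where the Jacobian matrix $D\eta$ is regarded as a linear vector field.

\begin{lemma}\label{lem:span}
Let $N$ be an $\fh$-submodule of a tensor module $M$.
\begin{enumerate}
\item If $\fh$ is dense at a point, the $F$-span of $N$ in $F\otimes_AM$ is stable under $F\otimes\fg_0$.
\item If $A$ has no $\fh$-stable ideals besides $0$ and $A$, and $N$ is an $A$-submodule of full rank, then $N=M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $K$-span of $N$ is stable under $\fh$. If $\sum f_i\eta_i=0$ with $f_i\in K$ and $\eta_i\in\fh$, the operator $m\mapsto\sum f_i(\eta_i\cdot m)$ equals $\rho(\sum f_iD\eta_i)$. The matrices $\sum f_iD\eta_i$ annihilate $\omega$, if present. They fill $K\otimes\fg_0$, because the $1$-jets of $\fh$ have rank $n+\dim\fg_0$ at one point and hence generically. This proves (1). For (2), the annihilator of $M/N$ is a nonzero stable ideal.
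\end{proof}

We will also use a simple remark. If a differential operator $\Delta$ between free $\bk[[u]]$-modules vanishes on all multiples of $u_1^r$, then $\Delta\circ u_1^r=0$, and so $\Delta=0$.

\section{Multiplication operators on the adjoint module}\label{sec:adjoint}

The next theorem is due to Razmyslov \cite{Raz88,Raz94}. We include a proof by his methods because we need the statement about jets. It applies equally to vector fields on a real manifold. Recall that for each $d$ there is a multilinear \emph{central polynomial} with integer coefficients, whose values on $d\times d$ matrices are scalar and not all zero \cite{For72}.

\begin{theorem}\label{thm:raz}
There is a multilinear associative polynomial $Q$ with integer coefficients, depending only on $n$, such that for all vector fields $\eta_i$ the operator $Q(\ad\eta_1,\dots,\ad\eta_N)$ is multiplication by a function $q(\eta_1,\dots,\eta_N)$. The value of this function at a point depends only on the $2$-jets of the $\eta_i$ there, and it is nonzero for suitable jets.
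\end{theorem}
\begin{proof}
Let $\fp\cong\mathfrak{sl}_{n+1}$ be spanned by the fields $\partial_i$, $u_i\partial_j$ and $u_i\sum_ju_j\partial_j$. Put $m=n^2+2n=\dim\fp$. Call a multilinear polynomial \emph{blocked} if its variables are divided into blocks of size $m$ and it is alternating in each block. Substituting the adjoint operators of a basis of $\fp$ into every block gives an endomorphism of $\fp$. It commutes with $\ad\fp$, so it is a scalar. We first find a blocked polynomial $P$ over $\mathbb Z$ for which this scalar is nonzero.

This property does not depend on the basis or on the field. We may therefore use the compact real form of $\fp$, with a basis $e_1,\dots,e_m$ orthonormal for the negative of the Killing form $\kappa$. The skew-symmetric matrices $Y_i=\ad e_i$ are linearly independent and generate the full matrix algebra. For matrices $E_j$ of rank one, the sum
\[
\sum_{\sigma\in S_m}\sgn(\sigma)\,E_0Y_{\sigma(1)}E_1\cdots Y_{\sigma(m)}E_m
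\]
is a rank one matrix times $\det(\varphi_j(Y_i))$, where the $\varphi_j$ can be any matrix coefficients. So it can be made nonzero. Expand the $E_j$ as words in the $Y_i$. We obtain a multilinear polynomial $f(x_1,\dots,x_m;y_1,\dots,y_r)$, alternating in the $x_i$, such that the matrices
\[
Z_a=f(Y_1,\dots,Y_m;Y_{a_1},\dots,Y_{a_r})
\]
are not all zero. Let $f^*$ be $f$ with its words reversed, and put $g=f(x;y)f^*(x';z)$. Substitute the basis for $x$ and $x'$, put $y_j=z_j=Y_{a_j}$, and sum over $a$. The result is $\pm\sum_aZ_aZ_a^{\mathsf T}\neq0$.

We now realize this sum by blocks. For new variables $y,z$, the operation
\[
h\longmapsto\sum_ih(x_1,\dots,[y,[z,x_i]],\dots,x_m)
\]
preserves alternation in the $x_i$ and multiplies values on $\fp$ by $\kappa(y,z)$. For each $j\leq r$, apply it to $g$ with new pairs of variables $(y_j^i,z_j^i)$, $2\leq i\leq m$. Then alternate over $y_j,y_j^2,\dots,y_j^m$ and over $z_j,z_j^2,\dots,z_j^m$. Since
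\[
\sum_{\sigma,\pi\in S_m}\sgn(\sigma\pi)\,e_{\sigma(1)}\otimes e_{\pi(1)}\prod_{i\geq2}\kappa(e_{\sigma(i)},e_{\pi(i)})=\pm(m-1)!\sum_ae_a\otimes e_a,
\]
we get a blocked polynomial $P$ as required.

Next evaluate $P(\ad\eta_1,\ad\eta_2,\dots)\zeta$ at a point. By taking Taylor expansions we may suppose all the fields homogeneous. The value vanishes unless their degrees add up to $-1$. There are only $n$ independent fields of degree $-1$ and $n^2$ of degree $0$. Hence $m$ independent homogeneous fields have total degree at least $0$, and in case of equality each has degree at most $1$. So only the value of $\zeta$ and the $2$-jets of the $\eta_i$ contribute. In particular $P(\ad\eta_1,\ad\eta_2,\dots)$ is linear over the functions.

Its values at the point span a $\mathrm{GL}_n$-stable space of matrices. This space contains the identity, by the choice of $P$. If it consists of scalars, take $Q=P$. Otherwise it contains all matrices, and we substitute copies of $P$ in disjoint variables into a central polynomial.
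\end{proof}

\begin{example}
For $n=1$ one can take the standard polynomial of degree three. Then $q$ is a nonzero multiple of the Wronskian of three vector fields.
\end{example}

\begin{corollary}\label{cor:rinehart}
In case (W), let $\fh\subset\cV$ be dense at $x$. Then $B=\{f\in A\mid f\fh\subset\fh\}$ is an $\fh$-stable subalgebra of transcendence degree $n$. If $C\subset B$ is a finitely generated subalgebra with the same fraction field $L$, then
\[
c\Der(C)\subset\fh\subset\Der(L)\quad\text{for some nonzero }c\in C.
\]
\end{corollary}
\begin{proof}
The identity $\eta(f)\mu=[\eta,f\mu]-f[\eta,\mu]$ shows that $B$ is stable. Clearly $B$ contains all values of $q$ on $\fh$.

Choose formal fields at $x$ on which $q$ is nonzero, and let the first one vary. This gives a nonzero differential operator, which cannot vanish on $u_1^3\fg$. So on suitable formal fields $q$ is a nonzero series without constant term. The same holds for sufficiently close approximations in $\fh$. Thus $B\neq\bk$, and $dB$ spans $T^*$ by Lemma \ref{lem:span}(1).

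It follows that $K$ is algebraic over $L$, and that $\fh$ embeds in $\Der(L)$ and contains an $L$-basis of it. Clearing the denominators of generators of $\Der(C)$ in this basis gives $c$.
\end{proof}

\section{Tensors vanishing along the diagonal}\label{sec:diagonal}

In this section we are in case (S) or (H), and $\fh\subset\cG$ is dense at $x$. Let $G$ be $\mathrm{SL}(T)$ or $\mathrm{Sp}(T)$ accordingly.

An element $\tau\in\cV\otimes_\bk\cV$ is a tensor field on $X\times X$. If it vanishes to order at least $p$ along the diagonal, it has a \emph{leading term} of degree $p$ in the tensor module $S^p\Omega^1\otimes_A\cV\otimes_A\cV$. We view this as a homogeneous polynomial in $z=u'-u''\in T$ with values in $T\otimes T$, where $u'$ and $u''$ are local coordinates on the two factors. Let $\cS^p$ be the $F$-span of the leading terms of degree $p$ of elements of $\fh\otimes\fh$, and put $\cS=\bigoplus_p\cS^p$.

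\begin{lemma}\label{lem:count}
The space $\cS$ is infinite dimensional. It is stable under $G$ and under differentiation in $z$.
\end{lemma}
\begin{proof}
Stability under $G$ follows from Lemma \ref{lem:span}(1). Applying $\ad\eta$ to the first factor of $\tau$ differentiates its leading term in the direction $\eta$, and $\fh$ spans $T$.

Choose finitely many elements of $\fh$ whose lowest terms at $x$ span $\fg_{-1}\oplus\fg_0\oplus\fg_1$. Let $\fh_r$ be the span of their brackets of length at most $r$. The lowest terms of $\fh_r$ span $\fg_j$ for all $j\leq r$. Hence $\dim\fh_r\geq cr^n$ for some $c>0$.

Take an affine open set with local coordinates, and filter its ring of functions by the degree in a finite set of generators. Each $\partial_j$ raises this degree by a bounded amount, so the coefficients of the elements of $\fh_r$ have degree $O(r)$. The tensor $\sum_i\eta_i\otimes\mu_i\in\fh_r\otimes\fh_r$ vanishes to order $p$ if
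\[
\sum_i(\partial^\alpha\eta_i^j)\,\mu_i^l=0\qquad\text{for all }j,l\text{ and }|\alpha|<p.
\]
For fixed $p$ these are $O(r^n)$ linear equations in at least $c^2r^{2n}$ unknowns. So there is a nonzero solution for large $r$. Its order of vanishing is finite and at least $p$.
\end{proof}

For a nonzero $\ell\in T^*$, let $T_\ell$ be the space of $e\in T$ such that the linear vector field $\ell\otimes e$ preserves $\omega$. It is $\ker\ell$ in case (S), and a line in $\ker\ell$ in case (H). Put
\[
E_\ell=\{w\in T\otimes T\mid\ell(z)^pw\in\cS^p\text{ for all }p\geq0\}.
\]

\begin{lemma}\label{lem:full}
We have $E_\ell=T_\ell\otimes T_\ell$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:count}, the graded dual of $\cS$ is an infinite dimensional graded quotient of the free module $F[T^*]\otimes(T\otimes T)^*$. Its support therefore contains a point $\ell\neq0$, and the dual of its fibre there is $E_\ell$. As $G$ is transitive on nonzero covectors, all $E_\ell$ are nonzero and are permuted by $G$. The equation $L_\eta\omega=0$, applied to each factor, gives $E_\ell\subset T_\ell\otimes T_\ell$. This settles case (H).

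In case (S), the stabilizer of the line $F\ell$ acts on $T_\ell$ as $\mathrm{GL}(T_\ell)$. So $E_\ell$ contains $S^2T_\ell$ or $\Lambda^2T_\ell$. We show that each of these forces the other.

From $\sum\eta\otimes\mu$ and $\sum\eta'\otimes\mu'$, of orders $p$ and $p'$, form $\sum[\eta,\eta']\otimes[\mu,\mu']\in\fh\otimes\fh$. This expression is bilinear and involves two derivatives. So it has order at least $p+p'-2$, and its term of that degree is given by the same expression in the leading terms, regarded as tensors with constant coefficients. The same holds for iterated brackets. We may therefore compute with the generating series $\exp(\ell(u')-\ell(u''))\,w$ for $w\in E_\ell$, using
\[
[\exp(\ell)\,a,\ \exp(\ell')\,b]=\exp(\ell+\ell')\,\bigl(\ell'(a)b-\ell(b)a\bigr).
\]
Let $e_1,\dots,e_n$ be a basis of $T$, with dual basis $e_i^*$.

Suppose that $E_\ell\supset\Lambda^2T_\ell$ for all $\ell$. Take $e_1\otimes e_3-e_3\otimes e_1\in E_{e_2^*}$ and $e_2\otimes e_3-e_3\otimes e_2\in E_{e_1^*}$. Bracketing both factors gives $\pm2e_3\otimes e_3\in E_{e_1^*+e_2^*}$, which is symmetric.

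Suppose instead that $E_\ell\supset S^2T_\ell$ for all $\ell$. Take $e_1\otimes e_1\in E_{e_3^*}$, $e_2\otimes e_2\in E_{e_1^*}$ and $e_3\otimes e_3\in E_{e_2^*}$. Bracket their first factors as $[[1,2],3]$ and their second factors as $[1,[2,3]]$. This gives $(e_3-e_2)\otimes(e_3-e_1)\in E_{e_1^*+e_2^*+e_3^*}$, which is not symmetric.
\end{proof}

\begin{proposition}\label{prop:functions}
Let $M$ be a tensor module whose fibre $\rho$ is irreducible over $\fg_0$. Suppose that $\rho(\ell\otimes e)^2\neq0$ for some $\ell$ and some $e\in T_\ell$. Then the image of $U(\fh)$ in $\End_\bk(M)$ contains a non-constant function.
\end{proposition}
\begin{proof}
Let $R$ be the algebra of $A$-linear operators in this image. Suppose that $\sum\eta_i\otimes\mu_i\in\fh\otimes\fh$ vanishes to order two. By \eqref{eq:tensor}, the element $\sum\eta_i\mu_i\in U(\fh)$ acts as
\[
\sum_i\Bigl(\sum_j\eta_i^j\,\rho(\partial_jD\mu_i)+\rho(D\eta_i)\rho(D\mu_i)\Bigr),
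\]
since the remaining terms contain fewer than two derivatives of the tensor. This operator belongs to $R$ and depends linearly on the leading term. The leading term $\ell(z)^2e\otimes e$ gives $-2\rho(\ell\otimes e)^2$, because $\ell(e)=0$. This matrix is nonzero and nilpotent. By Lemma \ref{lem:full}, $R$ contains a non-scalar operator $P$.

Let $J$ be the ideal of elements of $R$ that vanish at $x$. If $\eta\in\fh$ vanishes to order two at $x$, then $[\eta,P]\in J$. Suppose all these commutators are zero. By density, every element of $\fg$ vanishing to order two commutes with $P$. Now $\fg$ is the image of a first order operator on formal bivectors or functions. The remark ending Section \ref{sec:prelim} then shows that all of $\fg$ commutes with $P$. Thus $P$ is a constant matrix commuting with $\rho(\fg_0)$, which is a contradiction. Hence $J\neq0$.

By Lemma \ref{lem:span}(1), the unital algebra $FR$ is normalized by $F\otimes\fg_0$, which acts irreducibly on $F\otimes_AM$. Derivations preserve the radical of $FR$ and kill its central idempotents. So the radical is zero and the central idempotents are scalars, that is, $FR$ is a matrix algebra. In particular $FJ=FR$. A multilinear central polynomial for $FR$ therefore takes a nonzero value on $J$. This value is a nonzero function in $R$ that vanishes at $x$.
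\end{proof}

\begin{example}\label{ex:modules}
The proposition applies to $S^2_A\cV$ in case (H). In case (S) it applies to the traceless part of $\Omega^1\otimes_A\Lambda^2_A\cV$. In both cases the highest weight takes the value $2$ on the coroot of the highest root.
\end{example}

\section{Stable subalgebras of $A$}\label{sec:stable}

Fix generators $a_1,\dots,a_s$ of $A$. A valuation $w$ of $K$, trivial on $\bk$ and of any rank, is \emph{at infinity} if $\gamma_w=\min_iw(a_i)$ is negative. Every $a\in A$ then satisfies $w(a)\geq c\gamma_w$ for some positive integer $c$.

\begin{definition}
We consider two conditions on a subalgebra $\fh\subset\cV$.
\begin{enumerate}
\item[(T)] The map $\fh\to T_xX\oplus T_yX$ is surjective for all points $x\neq y$.
\item[(U)] For every $w$ at infinity and every positive integer $c$, there are $\eta\in\fh$ and $i$ with $w(\eta(a_i))<c\gamma_w$.
\end{enumerate}
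\end{definition}

\begin{lemma}\label{lem:stable}
Suppose that $\fh$ satisfies (T), and let $B\neq\bk$ be an $\fh$-stable subalgebra of $A$. Then $B$ has fraction field $K$. If $B$ contains a nonzero ideal of $A$, or if $\fh$ satisfies (U), then $B=A$.
\end{lemma}
\begin{proof}
A nonzero ideal cannot vanish at a point if it is stable under vector fields spanning the tangent space there, since all derivatives of its elements would vanish. So $A$ has no stable ideals besides $0$ and $A$.

Apply the same remark to the ideal of $A\otimes A$ generated by the elements $b\otimes1-1\otimes b$, $b\in B$. It shows that $B$ separates points. A finitely generated subalgebra of $B$ then does so too, and an injective dominant morphism is birational. Thus $B$ has fraction field $K$.

The largest ideal of $A$ contained in $B$ is stable, because $\eta(b)a=\eta(ba)-b\eta(a)$. If it is nonzero, then $B=A$.

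Finally assume (U). By Lemma \ref{lem:span}(2) we have $A\,dB=\Omega^1$, so $da_i=\sum_jg_{ij}\,db_j$ with $g_{ij}\in A$ and $b_j\in B$. If $A$ is not integral over $B$, some valuation $w$ at infinity is nonnegative on $B$. For $\eta\in\fh$ we have $\eta(b_j)\in B$, so $w(\eta(a_i))\geq\min_jw(g_{ij})$. This contradicts (U). Hence $A$ is a finite $B$-module with the same fraction field, and $B$ contains a nonzero ideal of $A$.
\end{proof}

\begin{theorem}\label{thm:main}
In each of the cases (W), (S), (H), the following conditions on a Lie subalgebra $\fh\subset\cG$ are equivalent.
\begin{enumerate}
\item $\fh$ contains $\cG'$.
\item $\fh$ is dense at some point and satisfies (T) and (U).
\item $\fh$ is dense at some point, and the only $\fh$-stable subalgebras of $A$ are $\bk$ and $A$.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$. Every element of $\fg$ has the form $\delta\beta$ in case (S), or $\xi_{\delta\eta}$ in case (H), with $\beta$ or $\eta$ formal. Formal tensor fields at two points can be approximated simultaneously by regular ones. This gives density and (T).

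For (U), write the identity of $\cV$ as $\sum_i\eta_i\otimes da_i$. Taking the trace gives $\sum_i(a^r\eta_i)(a_i)=na^r$ for all $a\in A$, so $\cV$ satisfies (U). In cases (S) and (H) we have respectively
\[
\delta(a\beta)-a\,\delta\beta=\pm i_{da}\beta,\qquad
\xi_{\delta(a^2\eta)}-2a\,\xi_{\delta(a\eta)}+a^2\xi_{\delta\eta}=2\eta(a)\xi_a.
\]
Hence $\cV=\sum_i(\cG'+a_i\cG'+a_i^2\cG')$, and $\cG'$ satisfies (U) as well.

$(2)\Rightarrow(3)$ is Lemma \ref{lem:stable}.

$(3)\Rightarrow(1)$. If $I$ were a nonzero proper stable ideal, $\bk+I^2$ would be a stable subalgebra different from $\bk$ and $A$. So Lemma \ref{lem:span}(2) applies, and in particular $A\fh=\cV$. In case (W), Corollary \ref{cor:rinehart} gives $B=A$, whence $\fh=A\fh=\cV$.

In the other cases let $M$ be the module of Example \ref{ex:modules}. The functions in the image of $U(\fh)$ form a stable subalgebra of $A$, which is all of $A$ by Proposition \ref{prop:functions}. So every $\fh$-submodule of $M$ is an $A$-submodule. By Lemma \ref{lem:span}, $M$ is a simple $\fh$-module.

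In case (H), the tensors $\Phi=\eta\otimes\mu+\mu\otimes\eta$ with $\eta,\mu\in\fh$ span a nonzero submodule of $M$, so they span $M$ over $\bk$. For $\xi_h\in\fh$ we have
\[
[\eta,[\mu,\xi_h]]+[\mu,[\eta,\xi_h]]=\xi_{\delta(\Phi(dh))}.
\]
These forms $dh$ generate $\Omega^1$, and the contraction $M\otimes_A\Omega^1\to\cV$ is surjective. So the fields $\Phi(dh)$ span $\cV$ over $\bk$, and $\fh\supset\cG'$.

In case (S), consider the symmetric tensors $\tau=\sum\eta_i\otimes\mu_i\in\fh\otimes\fh$ that vanish on the diagonal. Up to sign, the leading term of degree one of $\tau$ is the $A$-linear map
\[
\Phi_\tau:\cV\to\cV\otimes_A\cV,\qquad\Phi_\tau(\zeta)=\sum_i\eta_i\otimes[\zeta,\mu_i].
\]
Its values are skew because $\tau$ is symmetric, and it is traceless because the $\mu_i$ preserve $\omega$. Thus $\Phi_\tau\in M$.

Symmetrizing a tensor that vanishes on the diagonal replaces its leading term of degree one by the part with skew values. By Lemma \ref{lem:full}, some $\Phi_\tau$ is therefore nonzero. The $\Phi_\tau$ form an $\fh$-submodule, so they fill $M$. For $\zeta\in\fh$ we have
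\[
\delta\Bigl(\sum_i\eta_i\wedge[\zeta,\mu_i]\Bigr)=\sum_i[\eta_i,[\zeta,\mu_i]]\in\fh.
\]
Since $A\fh=\cV$ and the contraction $M\otimes_A\cV\to\Lambda^2_A\cV$ is surjective, $\fh$ contains $\delta(\Lambda^2_A\cV)$.
\end{proof}

In cases (S) and (H) the proof produces elements of $[\fh,\fh]$. Taking $\fh=\cG$ shows that $\cG'=[\cG,\cG]$.

\begin{example}
In case (W), none of the three conditions in (2) can be omitted. The divergence-free fields on $\mathbb A^3$ fail only density. The fields vanishing at a given point fail only (T). The algebra $\bk[u]\partial$ on the punctured line fails only (U).
\end{example}

\section{Generating vector fields}\label{sec:appl}

\subsection{Two generators}
By resolution of singularities, $X$ has a smooth projective compactification $\bar X$ whose boundary $D$ has simple normal crossings and is the support of an effective ample divisor $H$. Let $\Theta$ be the sheaf of vector fields on $\bar X$ tangent to $D$, and put $\cV_m=\Gamma(\bar X,\Theta(mH))\subset\cV$. For large $m$, the space $\cV_m$ realizes all jets of a given order of $\Theta(mH)$ at any two distinct points.

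\begin{lemma}\label{lem:free}
Let $\nabla_1,\nabla_2,\dots$ be operators on $\bk[[y_1,\dots,y_e]]^d$, each the sum of $\partial/\partial y_1$ and a matrix of series. Then the $r$-jets of the vectors $\nabla_{j(r+1)}\cdots\nabla_1f$, $0\leq j\leq l$, can be prescribed arbitrarily by choosing the jet of $f$ of order $(l+1)(r+1)$.
\end{lemma}
\begin{proof}
Let $|\alpha|\leq r$. The coefficient of $y^\alpha$ in the $j$th vector is a nonzero multiple of the coefficient of $y_1^{j(r+1)}y^\alpha$ in $f$, plus terms involving coefficients with a smaller exponent of $y_1$. These monomials are distinct, so the system is triangular.
\end{proof}

\begin{theorem}\label{thm:two}
For large $m$, all pairs $(\eta,\mu)$ in a dense open subset of $\cV_m\times\cV_{m+1}$ generate $\cV$.
\end{theorem}
\begin{proof}
We check condition (2) of Theorem \ref{thm:main} for the subalgebra $\fh$ generated by a general pair.

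\emph{Density.} Fix $x$ and take $\eta$ with $\eta(x)\neq0$. In suitable formal coordinates $\eta=\partial_1$. Lemma \ref{lem:free} with $r=3$ provides $\mu$ such that finitely many of the fields $(\ad\eta)^j\mu$ span the $3$-jets at $x$. This is an open condition on the pair.

\emph{Condition (T).} Having a common zero at a given point is a condition of codimension $2n>n$. So a general pair has no common zero in $X$. For $x\neq y$, one of the fields $\nu=\eta+c\mu$ with $c=0,1,2$ is then nonzero at both points. Fix the jets of $\nu$ at $x$ and $y$. By Lemma \ref{lem:free} with $r=0$, the values of $(\ad\nu)^j\mu$, $0\leq j\leq4n$, at the two points form an arbitrary $2n\times(4n+1)$ matrix. Its rank drops in codimension $2n+2$, which exceeds $\dim(X\times X)$. So a general pair satisfies (T).

\emph{Condition (U).} Cover $D$ by finitely many irreducible open subsets $Z$ of its smooth strata, such that $H$ has an equation $t$ near each $Z$. Put $e=\dim Z$. For $\zeta=t^{-N}\zeta_0\in\cV_N$, let $g_\zeta$ and $\beta_\zeta$ be the restrictions to $Z$ of $\zeta_0(t)/t$ and $\zeta_0$. Define a vector field on $\mathbb G_m\times Z$, with $t$ now the coordinate on $\mathbb G_m$, by
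\[
\bar\zeta=t^{-N}(g_\zeta\,t\partial_t+\beta_\zeta).
\]
This construction takes the bracket $\cV_N\times\cV_{N'}\to\cV_{N+N'}$ to the bracket of vector fields. For large $N$, the jets of $g_\zeta$ and $\beta_\zeta$ of a given order at a point of $Z$ are arbitrary. Let $\fn$ be the graded Lie algebra generated by $\bar\eta$ and $\bar\mu$. We claim that, for a general pair, $\fn$ spans the tangent space at $(1,p)$ for every $p\in Z$ and is not nilpotent.

If $e=0$, then $g_\eta g_\mu\neq0$, and all $(\ad\bar\eta)^j\bar\mu$ are nonzero because $m\neq m+1$.

Let $e\geq1$. Since $2e>e$, the general fields $\beta_\eta$ and $\beta_\mu$ have no common zero. Suppose, say, that $\beta_\eta(p)\neq0$. In formal coordinates with $\beta_\eta=\partial/\partial y_1$, the operator $\ad\bar\eta$ acts on the pairs $(g,\beta)$ as in Lemma \ref{lem:free}. Taking $r=0$ and $l=2e$ shows that $\fn$ fails to span at $(1,p)$ only in codimension greater than $e$. This proves the first assertion.

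Now fix $p$ and take $r=1$. We can arrange that some of the iterated brackets form a basis of the tangent space at $(1,p)$, while another has $g=0$ and $\beta=y_1\partial/\partial y_1$ to first order. The map sending a vector field to its value and its divergence at $(1,p)$ is then surjective on the span of these brackets. This is an open condition. It implies that an element of $\fn$ vanishing at $(1,p)$ acts with nonzero trace on the tangent space, which is a quotient of $\fn$. So $\fn$ is not nilpotent, and the claim follows.

The components of $\fn$ of degree greater than a given integer therefore span a nonzero ideal. It cannot vanish at $(1,p)$, since all its derivatives would vanish there too. Hence, for every $p\in D$ and arbitrarily large $N$, there is $\zeta\in\fh\cap\cV_N$ such that $t^N\zeta$ is nonzero in the fibre of $\Theta$ at $p$.

Let $w$ be a valuation at infinity, and let $p\in D$ be a closed point of its centre. Then $w\geq0$ on $\cO_{\bar X,p}$, and $w(t)>0$. The ring $\cO_{\bar X,p}[1/t]$ contains $A$, and over it the $da_i$ generate the $1$-forms. If (U) failed at $w$, there would be an integer $c$ such that the coefficients of all elements of $\fh$, in a local basis of $\Theta$, have value at least $-cw(t)$. But the field $\zeta$ above has a coefficient of value $-Nw(t)$, with $N$ arbitrarily large.
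\end{proof}

\subsection{The density property}
The variety $X$ is \emph{flexible} if its tangent spaces are spanned by locally nilpotent derivations of $A$. If moreover $n\geq2$, the group generated by their exponentials is transitive on ordered pairs of distinct points \cite[Theorem 0.1]{AFKKZ}.

Let $\fl$ be the Lie algebra generated by the locally nilpotent derivations $\partial$. Let $\fo$ be generated by $\fl$ and the fields $f\partial$ with $\partial^2f=0$. Over $\mathbb C$ all these generators are complete. Let $A_0\subset A$ be the subalgebra generated by the kernels of the nonzero locally nilpotent derivations. In case (S) we have $\fl\subset\cG$, since the unit $\exp(t\partial)^*\omega/\omega$ of $A[t]$ does not depend on $t$.

\begin{theorem}\label{thm:flexible}
Let $X$ be flexible with $n\geq2$.
\begin{enumerate}
\item A Lie subalgebra of $\cV$ containing $\fo$ equals $\cV$ if and only if it satisfies (U).
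\item If $A$ is integral over $A_0$, then $\fo=\cV$, and in case (S) we also have $\fl\supset\cG'$.
\item The hypothesis of (2) holds if $n=2$, or if $\mathrm{SL}_2$ acts nontrivially on $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose locally nilpotent derivations $\partial_1,\dots,\partial_n$ that are independent at a general point. Each kernel has transcendence degree $n-1$, and $f\partial_i\in\fl$ for $f\in\ker\partial_i$. For a general pair $(x,y)$ there are $f_i\in\ker\partial_i$ with $f_i(x)\neq f_i(y)$. So $\fl$ spans $T_xX\oplus T_yX$. As $\fl$ is stable under automorphisms, it satisfies (T).

Consider the lowest terms of elements of $\fl$ at a general point $x$. They include $\ell\otimes\partial_i(x)$ for every covector $\ell$ annihilating $\partial_i(x)$, and these matrices generate $\mathfrak{sl}_n$. Take $g\in\ker\partial_1$ with $g(x)=0$ and $dg(x)\neq0$. The field $g^2\partial_1$ gives a nonzero divergence-free term of degree one. Thus $\fl$ is dense at $x$ in case (S).

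Take also $f$ with $\partial_1^2f=0$, $f(x)=0$ and $(\partial_1f)(x)\neq0$. The fields $f\partial_1$ and $gf\partial_1$ give terms of degrees zero and one with nonzero divergence. So $\fo$ is dense at $x$ in case (W), and (1) follows from Theorem \ref{thm:main}.

For (2), let $B\neq\bk$ be an $\fl$-stable subalgebra. It has fraction field $K$ by Lemma \ref{lem:stable}. Let $f\in\ker\partial$ with $\partial\neq0$ locally nilpotent, and choose $b\in B$ with $\partial b\neq0$. Since $f^j\partial\in\fl$ for all $j$, we have $(\partial b)\,\bk[f]\subset B$.

By hypothesis $A$ is a finite module over the algebra generated by finitely many such $f$. Multiply the corresponding elements $\partial b$ together with a nonzero element of $B$ that sends the module generators into $B$. This gives $c\neq0$ with $cA\subset B$. So $B=A$ by Lemma \ref{lem:stable}, and Theorem \ref{thm:main} applies.

For (3), suppose first that $\mathrm{SL}_2$ acts nontrivially. Then $A$ is spanned by translates of highest weight vectors, so $A_0=A$.

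Now let $n=2$, and take non-constant $f_i\in\ker\partial_i$. They are algebraically independent. Let $C$ be the integral closure of $\bk[f_1,f_2]$ in $K$, and let $v$ be the valuation of a prime divisor of $\operatorname{Spec}C$. One of the two functions, say $f_2$, is non-constant on this divisor. So $v$ is trivial on the fraction field $L$ of $\ker\partial_2$. The ring $LA$ is a polynomial ring $L[y]$, in which $f_1$ has positive degree. From $v(f_1)\geq0$ we get $v(y)\geq0$, so $v\geq0$ on $A$. As $C$ is normal, it follows that $A\subset C$.
\end{proof}

\begin{corollary}\label{cor:adp}
A smooth flexible complex affine variety has the algebraic density property if it is a surface, or if it has dimension at least two and carries a nontrivial action of $\mathrm{SL}_2$.
\end{corollary}

\subsection{Compact manifolds}
Theorem \ref{thm:raz} also gives a criterion in the smooth category, where no condition at infinity is needed.

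\begin{theorem}
Let $\fh$ be a Lie algebra of smooth vector fields on a compact manifold of dimension at least two. Then $\fh$ is dense in the $C^\infty$ topology if and only if it realizes all pairs of $2$-jets at any two distinct points.
\end{theorem}
\begin{proof}
The condition is clearly necessary, so assume that it holds. The algebra $B$ of smooth functions $f$ with $f\fh\subset\fh$ is $\fh$-stable and contains the values of $q$ on $\fh$. By Theorem \ref{thm:raz} it separates points.

As in Corollary \ref{cor:rinehart}, at each point $x$ some element of $B$ has a non-constant Taylor series. Differentiating it along $\fh$ gives an element with nonzero differential at $x$. The differentials of $B$ at $x$ form a $\mathfrak{gl}_n$-stable subspace, so they fill the cotangent space.

By Nachbin's theorem \cite{Nac49}, a unital algebra of smooth functions that separates points and tangent vectors is $C^\infty$-dense. Finitely many $\eta_i\in\fh$ span every tangent space, and then $\sum_iB\eta_i\subset\fh$ is dense.
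\end{proof}

\end{document}
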